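\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\vaisala}{V\"ais\"al\"a}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth Bi-Lipschitz Extension in Negative Curvature, in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Tukia--\vaisala{}, Xie and Lukyanenko, a quasi-isometry of a negatively curved manifold with enough symmetry can be moved a bounded distance so as to become bi-Lipschitz. Except for real hyperbolic space, these theorems exclude dimension four.

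We show that every quasi-isometry between Hadamard manifolds of pinched negative curvature is at bounded distance from a volume-preserving bi-Lipschitz diffeomorphism. No group action is needed and no dimension is excluded. We also remove the dimension restriction from Lukyanenko's extension theorem for metric similarity spaces, and make the extension smooth.

In particular, every quasi-symmetry of the first Heisenberg group extends to a bi-Lipschitz diffeomorphism of the complex hyperbolic plane.
\end{abstract}

\maketitle

\section{Introduction}

A simply connected complete manifold with pinched negative curvature has a sphere at infinity. Its quasi-isometries act on this sphere by quasi-symmetries, and the action determines them up to bounded error. Recall that $f:X\to Y$ is an \emph{$(L,C)$-quasi-isometry} if every point of $Y$ is within $C$ of $f(X)$ and
\[L^{-1}d(x,y)-C\le d(fx,fy)\le L\,d(x,y)+C\qquad(x,y\in X).\]
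This says nothing about small scales. It is natural to ask how regular $f$ can be made without changing its boundary values.

Tukia and \vaisala{} \cite{TV} proved that a quasi-isometry of real hyperbolic space is always at bounded distance from a bi-Lipschitz homeomorphism. Their theorem has been extended in two directions.

\begin{thm}[Xie \cite{Xie}]\label{thm:xie}
A quasi-isometry between the universal covers of two closed negatively curved manifolds of dimension $n\ne4$ is at bounded distance from a bi-Lipschitz homeomorphism.
\end{thm}

The second extension concerns \emph{metric similarity spaces} $H^+=H\times\R^+$. These are Gromov hyperbolic manifolds modeled on the upper half-space; see Section \ref{sec:mss}.

\begin{thm}[Lukyanenko \cite{Luk}]\label{thm:luk}
If $H^+$ is a metric similarity space and $\dim H^+\ne4$, then each quasi-symmetry of $H$ is the boundary map of a bi-Lipschitz homeomorphism of $H^+$.
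\end{thm}

Both proofs use Sullivan's theory of Lipschitz structures \cite{Sul}. It yields maps that need not be smooth, and its approximation theorem fails in dimension four \cite{DS}. Neither result applies to the complex hyperbolic plane, and the four-dimensional case of Theorem \ref{thm:luk} is posed in \cite[Problem 4.16]{Luk}. We prove the following.

\begin{thm}\label{thm:hadamard}
Let $X$ and $Y$ be complete simply connected Riemannian manifolds of dimension $n\ge2$ with sectional curvatures in $[-b^2,-1]$. Every $(L,C)$-quasi-isometry $X\to Y$ is within distance $D$ of a volume-preserving $L'$-bi-Lipschitz $C^\infty$ diffeomorphism. The constants $D$ and $L'$ depend only on $n,b,L,C$.
\end{thm}

\begin{thm}\label{thm:mss}
Let $H_1^+$ and $H_2^+$ be metric similarity spaces of any dimension. Every quasi-symmetry of $H_1$ onto $H_2$ extends to a bi-Lipschitz $C^\infty$ diffeomorphism $H_1^+\to H_2^+$. Every quasi-isometry $H_1^+\to H_2^+$ that preserves the vertical direction is at bounded distance from such a diffeomorphism.
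\end{thm}

\begin{cor}\label{cor:heis}
Every quasi-symmetry of the first Heisenberg group, or of $S^3$ with its Carnot--Carath\'eodory metric, extends to a bi-Lipschitz diffeomorphism of $\Hyp^2_\C$.
\end{cor}

Theorems \ref{thm:hadamard} and \ref{thm:mss} both come from Theorem \ref{thm:main}, which concerns manifolds with a contracting flow toward a point at infinity. Like Tukia--\vaisala{} and Xie, we first replace the quasi-isometry by a homeomorphism that is uniformly continuous in both directions, and then improve it on one color of a colored cover at a time. There are two further ingredients. In place of Sullivan's theorem we use a pigeonhole argument, based on the finiteness of the homotopy groups of $\mathrm{TOP}/\mathrm{O}$. In dimension four we arrange that the homeomorphism preserves the levels of a smooth height function, so that all the topology takes place in dimension three. Section \ref{sec:compare} describes what is borrowed from earlier work.

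Section \ref{sec:background} fixes notation and states the results we quote from topology. Section \ref{sec:flows} introduces vertical flows and proves the main theorem. In Section \ref{sec:discussion} we deduce the statements above, compare them with the literature, and list some problems.

\section{Hyperbolicity and Bounded Geometry}\label{sec:background}

\subsection{Basics}
Manifolds have no boundary, and smooth means $C^\infty$. We write $d(F,G)=\sup_x d(Fx,Gx)$. A homeomorphism is \emph{uniform} if both it and its inverse are uniformly continuous. A statement holds \emph{near} a set if it holds on a neighborhood of that set. On $\R^n$ we use the maximum norm, with open cubes $Q_s=(-s,s)^n$ and open neighborhoods $N_\rho(Z)$. The supremum norm of a map into $\R^n$ is denoted $\|\cdot\|$.

Let $X$ be a proper geodesic Gromov hyperbolic space; see \cite[Chapter III.H]{BH}. A quasi-geodesic line has two distinct endpoints in $\partial X$, and a quasi-isometry $f$ induces a bijection $\partial f$ of boundaries. We use two more standard facts. Their constants depend only on the constants of hyperbolicity and of the quasi-geodesics.
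\begin{enumerate}
\item[(H1)] Quasi-geodesics with the same endpoints in $X\cup\partial X$ are at bounded Hausdorff distance.
\item[(H2)] Let $\gamma$ be a geodesic ray ending at $\omega$, and let $B(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$. This \emph{Busemann function} is $1$-Lipschitz. If $c$ is a quasi-geodesic with $c(+\infty)=\omega$, then $B(c(t))-B(c(s))\ge d(c(s),c(t))-\mathrm{const}$ for $s\le t$.
\end{enumerate}

\subsection{Bounded Geometry}
A Riemannian manifold has \emph{bounded geometry} if it is complete, its injectivity radius is positive, and its curvature tensor and each of its covariant derivatives are bounded. We allow countably many components, at infinite distance from each other. In such a manifold, normal charts of some fixed radius $r_0$ are $2$-bi-Lipschitz. The derivatives of the metric coefficients and of the transition maps are bounded independently of the charts \cite{Eich}.

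\begin{defi}
A smooth map between manifolds of bounded geometry, or open subsets of $\R^n$, is \emph{tame on} a set $A$ if its derivatives of each positive order are bounded on $A$, and its differential is invertible on $A$ with bounded inverse. We omit $A$ when it is the whole domain. A family of maps is tame if these bounds are independent of the member. An isotopy $u^s$ is tame if $(s,x)\mapsto(s,u^s(x))$ is tame.

A \emph{tame submersion} is a smooth real function $\beta$ whose derivatives of each positive order are bounded and which satisfies $\inf|d\beta|>0$.
\end{defi}

Tame diffeomorphisms are bi-Lipschitz. They are closed under composition and inversion.

\begin{lemma}\label{lem:cover}
Let $X$ be an $n$-manifold of bounded geometry. There is $N=N(n)$ such that for every small $r>0$ one can find charts $\kappa_j(z)=\exp_{x_j}(rz)$ on $Q_{10}$, $j\in J$, a coloring of $J$ by $1,\dots,N$, closed sets $\emptyset=A_0,A_1,\dots,A_N=X$, compact sets $Z_j\subset\overline{Q_6}$, and $\rho\in(0,1)$, with the following properties.
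\begin{enumerate}
\item The sets $\kappa_j(Q_{1/2})$ cover $X$. The sets $\kappa_j(Q_{10})$ form a locally finite family, and those of one color are disjoint.
\item If $j$ has color $i$, then $\kappa_j(N_\rho(Z_j))\subset A_{i-1}$ and $A_i\cap\kappa_j(Q_6)\subset\kappa_j(Z_j\cup Q_1)$.
\item $A_i$ is covered by $A_{i-1}$ and the sets $\kappa_j(Q_1)$ of color $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal $r/4$-separated set $\{x_j\}$, with an orthonormal frame at each point. By a volume count, each $\kappa_j(Q_{10})$ meets fewer than $N(n)$ of the others. This gives the coloring and (1).

Let $s_i=1-i/2N$, and let $A_i$ be the union of the sets $\kappa_k(\overline{Q_{s_i}})$ with $k$ of color at most $i$. For $j$ of color $i$, let $Z_j$ consist of the $z\in\overline{Q_6}$ such that $\kappa_j(z)\in\kappa_k(\overline{Q_{s_i}})$ for some $k$ of color less than $i$. Since the normal charts are $2$-bi-Lipschitz, (2) and (3) hold when $\rho$ is small compared with $1/N$.
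\end{proof}

Transplanting a fixed bump function to these charts and normalizing gives a partition of unity $\chi_j$ supported in $\kappa_j(Q_1)$. Its derivatives are uniformly bounded, and $\inf_j\int\chi_j>0$.

\subsection{Results from Topology}
We quote four classical theorems.

\begin{thm}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{thm:EK}
Let $P\subset\R^n$ be compact, $O$ an open neighborhood of $P$, and $\epsilon>0$. There is $\delta>0$ with the following property. If $u:Q_5\to\R^n$ is an embedding with $\|u-\id\|<\delta$ and $u=\id$ on $O\cap Q_5$, then $u$ agrees on $Q_4$ with a homeomorphism $\bar u$ of $\R^n$ that has compact support in $Q_5$, is the identity near $P$, and satisfies $\|\bar u-\id\|<\epsilon$.
\end{thm}

In \cite{EK}, $u$ is deformed inside a compact set to an embedding $u_1$ that is the identity on $Q_4$ and near $P$. One takes $\bar u=u\circ u_1^{-1}$, extended by the identity.

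Let $K$ be a closed subset of a topological manifold $M$. Two smooth structures on $M$ are \emph{concordant rel $K$} if they are the two ends of a smooth structure on $M\times[0,1]$ that is a product over a neighborhood of $K$.

\begin{thm}[Kirby--Siebenmann \cite{KS}]\label{thm:KS}
Suppose that $\dim M\ge5$, and fix a metric on $M$.
\begin{enumerate}
\item If $\Sigma,\Sigma'$ are concordant rel $K$, then there are diffeomorphisms $(M,\Sigma)\to(M,\Sigma')$ that are the identity near $K$ and are arbitrarily uniformly close to the identity.
\item Fix a smooth structure $\Sigma$. The concordance classes rel $K$ of structures equal to $\Sigma$ near $K$ correspond bijectively to the homotopy classes rel $K$ of maps $M\to\mathrm{TOP}/\mathrm{O}$ that send a neighborhood of $K$ to the base point.
\item The space $\mathrm{TOP}/\mathrm{O}$ is connected and has finite homotopy groups.
\end{enumerate}
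\end{thm}

These are Essay I, Theorem 4.1; Essay IV, Theorem 10.1; and Essay V, \S5 together with \cite{KM}. The next theorem is the usual combination of relative piecewise-linear approximation \cite{Moise,Bing} with the smoothing of piecewise-linear homeomorphisms \cite{Mun}.

\begin{thm}[Moise, Bing, Munkres]\label{thm:MM}
Let $h$ be a homeomorphism between smooth manifolds of dimension at most $3$ that is a local diffeomorphism near a closed set $K$. For any metric on the target, $h$ is a uniform limit of diffeomorphisms that agree with $h$ near $K$.
\end{thm}

\begin{thm}[Cerf \cite{Cerf}]\label{thm:cerf}
A diffeomorphism of $\R^3$ with compact support in an open cube is smoothly isotopic to the identity, by an isotopy with compact support in that cube.
\end{thm}

\section{Vertical Flows}\label{sec:flows}

\subsection{Motivating Example: The Complex Hyperbolic Plane}
We first outline the argument for a quasi-isometry $f$ of $\Hyp^2_\C$ that fixes a boundary point $\omega$. The geodesics ending at $\omega$ foliate the space, and $\partial f$ tells us where each of them should go. What remains is to choose a parametrization along each leaf.

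Let $B$ be a Busemann function at $\omega$. The function $B\circ f$ increases along the leaves at large scales. Averaging it along the leaves and mollifying gives a smooth function $\beta$ that increases at a definite rate. There is then exactly one map $h$ that moves the leaves as $\partial f$ prescribes and satisfies $B\circ h=\beta$. It turns out to be a uniform homeomorphism close to $f$.

The map $h$ carries the level sets of $\beta$ to horospheres, and these are $3$-manifolds. We approximate $h$ by tame diffeomorphisms on a closely spaced sequence of levels. Consecutive approximations differ by a small diffeomorphism, which we factor into boundedly many diffeomorphisms supported in disjoint cubes. Cerf's theorem and compactness then give isotopies, with uniform bounds, that fill the slabs between the levels.

\subsection{Vertical Flows: Definition and Structure}
In this subsection and the next, $X$ and $Y$ are connected Gromov hyperbolic manifolds of bounded geometry.

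\begin{defi}\label{def:flow}
A flow $\Phi$ on $X$, with orbits $\Orb(x)$, is a \emph{vertical flow toward} $\omega\in\partial X$ if:
\begin{enumerate}
\item[(F1)] The curves $t\mapsto\Phi_tx$ are quasi-geodesics with uniform constants, and they tend to $\omega$ as $t\to+\infty$.
\item[(F2)] $\Phi$ is uniformly continuous on $[-1,1]\times X$.
\item[(F3)] For all $R,\epsilon>0$ there is $T$ such that $\dist(\Phi_tx,\Orb(y))<\epsilon$ whenever $d(x,y)\le R$ and $t\ge T$.
\end{enumerate}
The flow is \emph{regular} if it is generated by a $C^1$ vector field $V$ with $V$ and $\nabla V$ bounded. A \emph{height function} is a uniformly continuous $\beta:X\to\R$ such that, for some $c>0$,
\begin{equation}\label{eq:height}
ct\le\beta(\Phi_tx)-\beta(x)\le t/c\qquad(x\in X,\ t\ge0).
\end{equation}
\end{defi}

Fix a vertical flow on $X$ toward $\omega$.

\begin{lemma}\label{lem:orbits}
Sending an orbit to its backward endpoint is a bijection from the set of orbits to $\partial X\setminus\{\omega\}$.
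\end{lemma}
\begin{proof}
Suppose that $\Orb(x)$ and $\Orb(y)$ have the same backward endpoint. By (H1), all the points $\Phi_{-t}x$ lie within a fixed distance $R$ of $\Orb(y)$. Applying (F3) to these points gives $\dist(x,\Orb(y))=0$. Orbits are closed by (F1), so $x\in\Orb(y)$.

Now let $\gamma$ be a geodesic line from $\xi\ne\omega$ to $\omega$. By (H1), the forward orbit of $\gamma(-k)$ is within Hausdorff distance $R$ of $\gamma([-k,\infty))$, with $R$ independent of $k$. It therefore contains a point $y_k=\Phi_{t_k}\gamma(-k)$ within $R$ of $\gamma(0)$, and $t_k\to\infty$. Let $y$ be a subsequential limit of the $y_k$. The whole orbit of $y$ lies within $R$ of $\gamma$, so its backward endpoint is $\xi$.
\end{proof}

\begin{lemma}\label{lem:height}
Suppose that $u:X\to\R$ satisfies, for some $A\geq1$ and all $x,y\in X$, $t\ge0$,
\[|u(x)-u(y)|\le A\,d(x,y)+A,\qquad u(\Phi_tx)-u(x)\ge t/A-A.\]
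Then there is a height function at bounded distance from $u$. If the flow is regular, it can be chosen to be a tame submersion.
\end{lemma}
\begin{proof}
The restriction of $u$ to a maximal $1$-separated set is Lipschitz. Extending it, and increasing $A$, we may assume that $u$ is Lipschitz. Put $T=2A^2$ and
\[\beta(x)=\frac1T\int_0^Tu(\Phi_sx)\,ds.\]
By (F1), $\beta-u$ is bounded. By (F2), $\beta$ is uniformly continuous. The derivative
\[\frac{d}{dt}\beta(\Phi_tx)=\frac{u(\Phi_{t+T}x)-u(\Phi_tx)}{T}\]
is at least $1/2A$, and is bounded above by (F1). So $\beta$ is a height function.

If the flow is regular, the maps $\Phi_s$ with $0\le s\le T$ are uniformly Lipschitz. Hence $\beta$ is Lipschitz, and $V\beta\ge1/2A$ almost everywhere. Let $\beta_j$ be the convolution of $\beta$, in the chart $\kappa_j$, with a nonnegative mollifier of radius $\eta$. Since $\beta$ and $V$ are Lipschitz, on $\kappa_j(Q_1)$ we have $|\beta_j-\beta|=O(\eta)$ and $V\beta_j\ge1/2A-O(\eta)$, uniformly in $j$. The function $\tilde\beta=\sum\chi_j\beta_j$ satisfies
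\[V\tilde\beta=\sum\chi_jV\beta_j+\sum(V\chi_j)(\beta_j-\beta)\ge1/2A-O(\eta).\]
For a fixed small $\eta$, its derivatives of each positive order are bounded. It is the required function.
\end{proof}

By (H2), the lemma applies to a Busemann function at $\omega$, so height functions exist. Each of them maps every orbit homeomorphically onto $\R$.

\begin{lemma}\label{lem:close}
Let $\beta$ be a height function. For each $\epsilon>0$ there is $\epsilon'>0$ such that $\dist(y,\Orb(z))<\epsilon'$ and $|\beta(y)-\beta(z)|<\epsilon'$ imply $d(y,z)<\epsilon$.
\end{lemma}
\begin{proof}
Choose $s$ with $d(y,\Phi_sz)<\epsilon'$. By uniform continuity of $\beta$, the difference $|\beta(\Phi_sz)-\beta(z)|$ is small. Hence $|s|$ is small by \eqref{eq:height}, and $\Phi_sz$ is close to $z$ by (F2).
\end{proof}

\begin{cor}\label{cor:contractible}
$X$ is contractible.
\end{cor}
\begin{proof}
Let $p_s(x)$ be the point of $\Orb(x)$ at height $s$. The map $p_s$ is continuous, and it is homotopic to the identity along the orbits. Let $K$ be compact and $x_0\in K$. By (F3) and Lemma \ref{lem:close}, for large $s$ the set $p_s(K)$ lies in an embedded normal ball about $p_s(x_0)$. Thus all homotopy groups of $X$ vanish.
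\end{proof}

\subsection{Extension from the Boundary}

\begin{prop}\label{prop:uniform}
Let $\Phi,\Phi'$ be vertical flows on $X,Y$ toward $\omega,\omega'$, and let $f:X\to Y$ be a quasi-isometry with $\partial f(\omega)=\omega'$. There are height functions $\beta,\beta'$ and a uniform homeomorphism $h:X\to Y$ with
\[d(h,f)<\infty\qquad\text{and}\qquad\beta'\circ h=\beta.\]
If both flows are regular, then $\beta$ and $\beta'$ can be chosen to be tame submersions.
\end{prop}
\begin{proof}
Let $B$ be a Busemann function at $\omega'$. The images under $f$ of the orbits of $\Phi$ are uniform quasi-geodesics tending to $\omega'$. By (H2), Lemma \ref{lem:height} applies both to $B$ on $Y$ and to $B\circ f$ on $X$. We obtain height functions $\beta'$ and $\beta$ such that $\beta'\circ f-\beta$ is bounded. Let $c$ be a constant as in \eqref{eq:height} for both.

By Lemma \ref{lem:orbits}, $\partial f$ induces a bijection between the orbits of $\Phi$ and those of $\Phi'$. Let $h(x)$ be the point of height $\beta(x)$ on the orbit corresponding to $\Orb(x)$. Then $h$ is a bijection that maps orbits onto orbits and preserves height.

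By (H1), $f(x)$ is at bounded distance from a point $y\in\Orb(h(x))$. The heights of $y$ and $h(x)$ differ by a bounded amount, so $d(y,h(x))$ is bounded by \eqref{eq:height} and (F1). Thus $d(h,f)<\infty$. In particular, $h$ and $h^{-1}$ are quasi-isometries.

Choose $R$ so that $d(x,y)\le1$ implies $d(hx,hy)\le R$. Given $\epsilon>0$, take $\epsilon'$ from Lemma \ref{lem:close} for $\beta'$. Take $T$ from (F3) for $\Phi'$, $R$ and $\epsilon'$, and put $\tau=T/c^2$. If $x$ and $y$ are close enough, uniformly in their position, then
\[d(\Phi_{-\tau}x,\Phi_{-\tau}y)\le1\qquad\text{and}\qquad|\beta(x)-\beta(y)|<\epsilon'.\]
The points $x'=h(\Phi_{-\tau}x)$ and $y'=h(\Phi_{-\tau}y)$ are then within distance $R$. The height of $h(x)$ exceeds that of $x'$ by at least $c\tau$. Hence $h(x)=\Phi'_tx'$ with $t\ge c^2\tau=T$. By (F3), $h(x)$ is within $\epsilon'$ of $\Orb(y')=\Orb(h(y))$, and Lemma \ref{lem:close} gives $d(hx,hy)<\epsilon$.

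So $h$ is uniformly continuous. The same argument applies to $h^{-1}$.
\end{proof}

\begin{remark}\label{rem:uniform}
The bounds and moduli of continuity produced here depend only on the quasi-isometry constants of $f$, the dimension, the constants of hyperbolicity and bounded geometry, and the constants and moduli in Definition \ref{def:flow}.
\end{remark}

\subsection{Finiteness for Small Embeddings}
A smooth embedding that is close to the identity can be cut off topologically. There may be an obstruction to cutting it off smoothly, but the obstruction takes only finitely many values.

\begin{lemma}[Finiteness Lemma]\label{lem:finite}
Let $n\ne4$. Let $P\subset\R^n$ be a compact polyhedron, $O$ an open neighborhood of $P$, and $\epsilon>0$. There is $\delta>0$ such that the set of smooth embeddings
\[u:Q_5\to\R^n\quad\text{with}\quad\|u-\id\|<\delta,\quad u=\id\text{ on }O\cap Q_5\]
splits into finitely many classes with the following property. For $u,u'$ in the same class there is a diffeomorphism $v$ of $\R^n$, with compact support in $Q_5$, such that
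\[v=\id\text{ near }P,\qquad\|v-\id\|<\epsilon,\qquad u\circ v=u'\text{ on }Q_2.\]
If $n\le3$, one class suffices.
\end{lemma}
\begin{proof}
Assume that $\epsilon<1$, and take $\delta$ from Theorem \ref{thm:EK} with error $\epsilon/3$. Choose $\bar u$ for each $u$. Let $\Sigma_u$ be the image under $\bar u$ of the standard smooth structure, and put
\[K=P\cup\overline{Q_3}\cup(\R^n\setminus Q_5).\]
Near $P$ and near $\R^n\setminus Q_5$, the map $\bar u$ is the identity. On $Q_{7/2}\subset\bar u(Q_4)$, its inverse is the smooth embedding $u^{-1}$. Hence $\Sigma_u$ is standard near $K$.

If $n\ge5$, put $u$ and $u'$ in the same class when $\Sigma_u$ and $\Sigma_{u'}$ are concordant rel $K$. Since $K$ is a subpolyhedron and $\R^n/K$ is a finite complex, there are finitely many classes by Theorem \ref{thm:KS}(2) and (3). If $n\le3$, put all the embeddings in one class.

Let $u,u'$ be in the same class. Theorem \ref{thm:KS}(1) or Theorem \ref{thm:MM} gives a diffeomorphism $e:(\R^n,\Sigma_{u'})\to(\R^n,\Sigma_u)$ with $e=\id$ near $K$ and $\|e-\id\|<\epsilon/3$. Then
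\[v=\bar u^{-1}\circ e\circ\bar u'\]
is a diffeomorphism for the standard structure. It is within $\epsilon$ of the identity, and equals the identity near $P\cup(\R^n\setminus Q_5)$. For $z\in Q_2$, the point $\bar u'(z)=u'(z)$ lies in $Q_3$ and is fixed by $e$. So $v(z)\in Q_4$ and $u(v(z))=u'(z)$.
\end{proof}

We apply this to families. Given $\rho\in(0,1)$, fix a cubical grid of mesh $\sigma<\rho/10$. For compact $Z\subset\overline{Q_6}$, let $P(Z)$ be the union of the closed grid cubes that meet $Z$. Only finitely many sets $P(Z)$ occur, and
\begin{equation}\label{eq:grid}
Z\subset P(Z),\qquad N_{9\sigma}(P(Z))\subset N_\rho(Z).
\end{equation}
Let $\delta_0(\epsilon,\rho)$ be the least of the constants given by Lemma \ref{lem:finite} for $P=P(Z)$, $O=N_\sigma(P)$ and error $\epsilon/2$.

\begin{lemma}\label{lem:step}
Let $n\ne4$, $\epsilon>0$ and $\rho\in(0,1)$. There is $\delta\in(0,1)$ with the following property. Let $g_j:Q_9\to\R^n$, $j\in J$, be a uniformly bounded family of smooth embeddings, and let $Z_j\subset\overline{Q_6}$ be compact. Assume that:
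\begin{enumerate}
\item[(a)] the family $(g_j)$ is tame on the sets $N_\rho(Z_j)$;
\item[(b)] $J$ has a finite partition such that, for $j,k$ in the same part, $g_j(Q_8)\subset g_k(Q_9)$ and $\|g_k^{-1}g_j-\id\|<\delta$ on $Q_8$.
\end{enumerate}
Then there are diffeomorphisms $v_j$ of $\R^n$, with compact support in $Q_6$ and $\|v_j-\id\|<\epsilon$, such that the family $(g_j\circ v_j)$ is tame on the sets $Z_j\cup Q_1$.
\end{lemma}

Note that $\delta$ does not depend on the bounds in (a).

\begin{proof}
Take $\delta=\min\{\delta_0(\epsilon,\rho)/2,\epsilon/2,\sigma\}$. We may refine the partition into finitely many smaller parts and treat each separately. So assume that there is one part and that $P(Z_j)=P$ for all $j$. Fix a smooth function $\chi:\R^n\to[0,1]$ that equals $1$ on $N_{2\sigma}(P)\cap Q_{11/2}$ and has compact support in $N_{3\sigma}(P)\cap Q_6$.

By (a), \eqref{eq:grid} and the Arzel\`a--Ascoli theorem, a further refinement makes the $g_j$ as close to each other as we wish in $C^1$ on $N_{5\sigma}(P)$. Fix an index $k$ and put $u_j=g_k^{-1}g_j$. By (a), the inverse function theorem applies to $g_k$ on $N_{5\sigma}(P)$ with bounds independent of $k$. Hence on $N_{3\sigma}(P)$ the family $(u_j)$ is tame, and is as close to the identity in $C^1$ as we wish. We may therefore assume that the maps
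\[w_j=\id+\chi\cdot(u_j-\id)\]
satisfy $\|Dw_j-I\|<1/2$. They form a tame family of diffeomorphisms of $\R^n$, with compact support in $Q_6$ and $\|w_j-\id\|<\delta$.

Let $u_j'=u_j\circ w_j^{-1}$ on $Q_5$. Then $\|u_j'-\id\|<2\delta$. If $z\in N_\sigma(P)\cap Q_5$, then $\chi=1$ at $w_j^{-1}(z)$, so $u'_j(z)=z$. Thus Lemma \ref{lem:finite} applies, and the $u_j'$ fall into finitely many classes.

Choose one representative $u'_l$ from each class. For $u_j'$ in the class of $u_l'$, let $v_j'$ be the diffeomorphism given by that lemma, so that $u_j'v_j'=u_l'$ on $Q_2$. Set $v_j=w_j^{-1}v_j'$. Then $\|v_j-\id\|<\delta+\epsilon/2\le\epsilon$.

On $Q_2$ we have
\[g_jv_j=g_ku_j'v_j'=g_ku_l'.\]
Only finitely many smooth embeddings of $Q_2$ occur on the right, so the family is tame on $Q_1$. Near $Z_j$ we have $g_jv_j=g_jw_j^{-1}$, and $w_j^{-1}(Z_j)\subset N_\rho(Z_j)$. So the family is tame on $Z_j$ by (a).
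\end{proof}

\subsection{Bi-Lipschitz Approximation}

\begin{thm}\label{thm:smoothing}
Let $h:X\to Y$ be a uniform homeomorphism between manifolds of bounded geometry of dimension $n\ne4$. If $h$ is a uniform limit of diffeomorphisms, then it is a uniform limit of tame diffeomorphisms.
\end{thm}
\begin{proof}
Use Lemma \ref{lem:cover} on $X$, with $r$ so small that $h(\kappa_j(Q_{10}))$ lies in the ball of radius $r_0/2$ about $h(x_j)$. Let $\lambda_j$ be a normal chart of $Y$ of radius $r_0$ centered at $h(x_j)$. Fix $0<\epsilon<r_0/2$. To a diffeomorphism $G$ with $d(G,h)<\epsilon$ we associate the uniformly bounded family of embeddings $g_j=\lambda_j^{-1}G\kappa_j$ of $Q_9$.

Step 1 (Local models). We claim that for each $\delta\in(0,1)$ there is $\delta'>0$ such that $d(G,h)<\delta'$ implies condition (b) of Lemma \ref{lem:step}.

The maps $h_j=\lambda_j^{-1}h\kappa_j$ are equicontinuous and uniformly bounded on $\overline{Q_9}$. So $J$ has a finite partition with $\|h_j-h_k\|<\delta'$ within each part. Take $j,k$ in one part and $z\in Q_8$, and let $x=G^{-1}(\lambda_kg_j(z))$. Then $h(x)$ is within $\delta'$ of $\lambda_kg_j(z)$, which in turn is within $O(\delta')$ of $\lambda_kh_k(z)=h(\kappa_kz)$. Since $h^{-1}$ is uniformly continuous, for small $\delta'$ we get $x=\kappa_k(z')$ with $|z'-z|<\delta/2$. As $g_k(z')=g_j(z)$, this proves the claim.

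Step 2 (Errors). Put $\epsilon_N=\epsilon$, and work downward. Given $\epsilon_i$, choose $\theta_i>0$ so that $|z-z'|<\theta_i$ implies $d(h\kappa_jz,h\kappa_jz')<\epsilon_i/2$ for all $j$. Take $\delta$ from Lemma \ref{lem:step} for $\theta_i$ and $\rho$, and take $\delta'$ from Step 1. Set $\epsilon_{i-1}=\min\{\delta',\epsilon_i/2\}$.

Step 3 (Induction on colors). We construct diffeomorphisms $G_i$, tame on $A_i$, with $d(G_i,h)<\epsilon_i$. The hypothesis provides $G_0$.

Given $G_{i-1}$, consider its maps $g_j$ for $j$ of color $i$. They satisfy (a) by Lemma \ref{lem:cover}(2), and (b) by Step 1. Let $v_j$ be given by Lemma \ref{lem:step}. Define a diffeomorphism $v$ of $X$ to be $\kappa_jv_j\kappa_j^{-1}$ on each $\kappa_j(Q_6)$ of color $i$, and the identity elsewhere. Put $G_i=G_{i-1}\circ v$. Then
\[d(G_i,h)\le d(G_{i-1},h)+d(h\circ v,h)<\epsilon_i.\]

A point of $A_i$ that lies in a cube $\kappa_j(Q_6)$ of color $i$ lies in $\kappa_j(Z_j\cup Q_1)$, and $G_i$ is tame on the union of these sets. Any other point of $A_i$ belongs to $A_{i-1}$, and $G_i=G_{i-1}$ near it. Hence $G_i$ is tame on $A_i$. Since $A_N=X$, the map $G_N$ is the required approximation.
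\end{proof}

\begin{cor}\label{cor:smoothing}
Let $h:X\to Y$ be a uniform homeomorphism between $n$-manifolds of bounded geometry. Suppose that $n\le3$, or that $n\ge5$ and the components of $X$ are contractible. Then $h$ is a uniform limit of tame diffeomorphisms.
\end{cor}
\begin{proof}
It suffices to approximate $h$ by diffeomorphisms. For $n\le3$ this is Theorem \ref{thm:MM}. For $n\ge5$, the structure pulled back by $h$ is concordant to the given one, by Theorem \ref{thm:KS}(2) and (3). Part (1) of that theorem gives homeomorphisms $e$ arbitrarily close to the identity for which $h\circ e$ is a diffeomorphism. These converge uniformly to $h$, because $h$ is uniformly continuous.
\end{proof}

\subsection{Dimension Four}
We first produce tame isotopies in dimension three, locally and then globally.

\begin{lemma}\label{lem:localisotopy}
For $\epsilon>0$ and $\rho\in(0,1)$ there is $\delta>0$ with the following property. Let $Z_j\subset\overline{Q_6}$ be compact, and let $u_j:Q_9\to\R^3$ be a tame family of embeddings with $\|u_j-\id\|<\delta$ and $u_j=\id$ on $N_\rho(Z_j)$. Then there is a tame family of isotopies $v_j^s$ of $\R^3$, $0\le s\le1$, with compact support in $Q_5$, such that
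\[v_j^0=\id,\qquad\|v_j^1-\id\|<\epsilon,\qquad v_j^1=u_j\text{ on }Z_j\cup Q_1.\]
\end{lemma}
\begin{proof}
Take $\delta=\min\{\delta_0(\epsilon,\rho),\epsilon/4,1/4\}$. Fix a smooth $\chi:\R^3\to[0,1]$ that equals $1$ on $Q_1$ and has compact support in $Q_2$. As before, we split the family into finitely many parts and treat each separately. We may thus assume that $P(Z_j)=P$ for all $j$, and that the maps $u_k^{-1}u_j$ are as close to the identity in $C^1(Q_2)$ as we wish. Fix $k$. Then
\[w_j^s=\id+s\chi\cdot(u_k^{-1}u_j-\id)\]
is a tame family of isotopies with $\|w_j^1-\id\|<2\delta$.

In dimension three, Lemma \ref{lem:finite} has only one class. Applied to the identity and $u_k$, it gives a diffeomorphism $v$ with compact support in $Q_5$ such that $v=u_k$ on $Q_2$, $v=\id$ near $P$, and $\|v-\id\|<\epsilon/2$. Let $v^s$ be an isotopy from the identity to $v$ given by Theorem \ref{thm:cerf}, and put $v_j^s=v^s\circ w_j^s$. This family is tame, since one isotopy $v^s$ serves for all $j$.

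On $Q_1$ the map $w_j^1=u_k^{-1}u_j$ takes values in $Q_2$, so $v_j^1=u_j$ there. On $Z_j\subset P$, the maps $u_j$, $u_k$, $w_j^1$ and $v$ are all the identity. Finally, $\|v_j^1-\id\|<\epsilon/2+2\delta\le\epsilon$.
\end{proof}

\begin{prop}\label{prop:isotopy}
Let $S$ be a $3$-manifold of bounded geometry and $\epsilon>0$. There is $\delta>0$ such that every tame diffeomorphism $u$ of $S$ with $d(u,\id)<\delta$ is joined to the identity by a tame isotopy $u^s$ with $d(u^s,\id)<\epsilon$ for all $s$.
\end{prop}
\begin{proof}
Use Lemma \ref{lem:cover}, with $r$ so small that the cubes $\kappa_j(Q_{10})$ have diameter less than $\epsilon/2N$. We construct tame diffeomorphisms $u=u_0,u_1,\dots,u_N$ with $u_i=\id$ on $A_i$.

Suppose that $u_{i-1}$ is given and is close enough to the identity. Apply Lemma \ref{lem:localisotopy} to the maps $\kappa_j^{-1}u_{i-1}\kappa_j$ with $j$ of color $i$. The resulting isotopies combine to a tame isotopy $V_i^s$ of $S$, supported in the cubes of color $i$. By Lemma \ref{lem:cover}(2) and (3), $V_i^1=u_{i-1}$ on $A_i$. Put $u_i=(V_i^1)^{-1}\circ u_{i-1}$.

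By Lemma \ref{lem:localisotopy}, $d(u_i,\id)$ can be made as small as we wish by taking $d(u_{i-1},\id)$ small, whatever the bounds on the derivatives. Choosing the errors downward from $i=N$, we find $\delta$ for which all $N$ steps can be carried out.

Since $u_N=\id$, the tame isotopy $u^s=V_1^s\circ\dots\circ V_N^s$ joins the identity to $u$. Each factor moves points by at most $\epsilon/2N$.
\end{proof}

\begin{thm}\label{thm:four}
Let $X,Y$ be $4$-manifolds of bounded geometry with tame submersions $\beta:X\to\R$ and $\beta':Y\to\R$. Every uniform homeomorphism $h:X\to Y$ with $\beta'\circ h=\beta$ is a uniform limit of tame diffeomorphisms.
\end{thm}
\begin{proof}
Step 1 (Level sets). Let $S_t=\beta^{-1}(t)$, and let $\psi$ be the flow of $\nabla\beta/|\nabla\beta|^2$. This vector field is bounded together with all its derivatives, and $\psi_a(S_t)=S_{t+a}$.

By the implicit function theorem in normal charts, each $S_t$ is, in balls of a fixed size, the graph of a function with uniformly bounded derivatives. Therefore the disjoint union $S=\bigsqcup_{t\in\Q}S_t$, with the induced Riemannian metrics, has bounded geometry. For the same reason, two points of one level that are close in $X$ are close in that level, uniformly in $t$.

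Define $S'_t$, $\psi'$ and $S'$ in the same way for $Y$. Then $h$ induces a uniform homeomorphism $S\to S'$.

Step 2 (Approximation on levels). Fix $\epsilon>0$, and take $\delta$ from Proposition \ref{prop:isotopy} for $S$ and $\epsilon$. Let $\tau\in(0,\epsilon)$ be a small rational number. By Corollary \ref{cor:smoothing} there is a tame family of diffeomorphisms $F_t:S_t\to S_t'$, $t\in\Q$, within $\tau$ of $h$. For $t\in\tau\Z$ put
\[u_t=F_t^{-1}\circ\psi'_{-\tau}\circ F_{t+\tau}\circ\psi_\tau:S_t\to S_t.\]
These maps form a tame family. The flows move points by $O(\tau)$ in time $\tau$, and $h$ is uniform. Hence $\sup_td(u_t,\id)\to0$ as $\tau\to0$. Fix $\tau$ so that this supremum is less than $\delta$.

Apply Proposition \ref{prop:isotopy} to the map of $S$ given by the $u_t$, and by the identity on the other levels. We get a tame family of isotopies $u_t^s$ from the identity to $u_t$ that move points by less than $\epsilon$. Reparametrize them to be stationary near $s=0$ and $s=1$.

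Step 3 (Filling the slabs). For $t\in\tau\Z$, $x\in S_t$ and $0\le s\le1$, define
\[F(\psi_{s\tau}x)=\psi'_{s\tau}\bigl(F_t(u_t^s(x))\bigr).\]
For $x\in S_t$ and small $|a|$, the formulas on the two slabs adjacent to $S_t$ both give $F(\psi_ax)=\psi'_aF_t(x)$. So $F$ is a well-defined diffeomorphism $X\to Y$.

The maps $(s,x)\mapsto\psi_{s\tau}x$ identify the products $[0,1]\times S_t$ with the slabs by a tame family of diffeomorphisms, and likewise in $Y$. In these coordinates $F$ is $(s,x)\mapsto(s,F_tu_t^s(x))$. Thus $F$ is tame.

Finally, $F(\psi_{s\tau}x)$ is within $O(\epsilon)$ of $h(u_t^sx)$, and $u_t^sx$ is within $O(\epsilon)$ of $\psi_{s\tau}x$. Since $h$ is uniformly continuous, $d(F,h)\to0$ as $\epsilon\to0$.
\end{proof}

\subsection{Main Theorem}

\begin{thm}[Main Theorem]\label{thm:main}
Let $X,Y$ be connected Gromov hyperbolic manifolds of bounded geometry, with vertical flows toward $\omega,\omega'$. In dimension four, assume that the flows are regular. Then every quasi-isometry $f:X\to Y$ with $\partial f(\omega)=\omega'$ is at bounded distance from a tame, and hence bi-Lipschitz, diffeomorphism $F$.

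Moreover, $d(F,f)$ and the tameness bounds of $F$ can be taken uniform over any countable family of such maps for which the data listed in Remark \ref{rem:uniform} are uniform.
\end{thm}
\begin{proof}
Proposition \ref{prop:uniform} gives a uniform homeomorphism $h$ at bounded distance from $f$. In particular, $X$ and $Y$ have the same dimension $n$. If $n\ne4$, apply Corollaries \ref{cor:contractible} and \ref{cor:smoothing}. If $n=4$, choose the height functions to be tame submersions and apply Theorem \ref{thm:four}.

For a family $f_m:X_m\to Y_m$, Remark \ref{rem:uniform} shows that the maps $h_m$ together form a uniform homeomorphism $\bigsqcup X_m\to\bigsqcup Y_m$. In dimension four, the height functions together form tame submersions. Corollary \ref{cor:smoothing} and Theorem \ref{thm:four} allow disconnected manifolds, so we may apply them to the disjoint unions.
\end{proof}

\section{Discussion}\label{sec:discussion}
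We now apply the main theorem to the spaces of the introduction, and then relate it to earlier work.

\subsection{Pinched Hadamard Manifolds}
Let $X$ be as in Theorem \ref{thm:hadamard}, with metric $g$. Its curvature need not have bounded derivatives. However, by a theorem of Abresch \cite[Theorem 1.12]{CFG}, there is a metric $\tilde g$ with $g/2\le\tilde g\le2g$ such that $\nabla-\tilde\nabla$, the curvature of $\tilde g$, and each covariant derivative of that curvature are bounded in terms of $n$, $b$ and the order of the derivative. Volumes of small balls are bounded below, so the injectivity radius of $\tilde g$ is bounded below in terms of $n$ and $b$ \cite{CGT}. Thus $(X,\tilde g)$ is Gromov hyperbolic and has bounded geometry.

\begin{prop}\label{prop:hadamard}
For each $\omega\in\partial X$, the manifold $(X,\tilde g)$ has a regular vertical flow toward $\omega$, with constants depending only on $n$ and $b$.
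\end{prop}
\begin{proof}
The conditions of Definition \ref{def:flow} are preserved in passing from $g$ to $\tilde g$, so we check them for $g$. A Busemann function $B$ at $\omega$ is $C^2$, and the eigenvalues of its Hessian on $(\nabla B)^\perp$ lie in $[-b,-1]$ \cite{HI}. The flow $\Phi$ of $V=\nabla B$ is therefore regular, which implies (F2). Its orbits are unit speed geodesics tending to $\omega$, which gives (F1).

The Hessian bound also gives $|d\Phi_t(v)|\le e^{-t}|v|$ for $v\perp V$ and $t\ge0$. Let $\gamma$ be the geodesic from $x$ to $y$, of length at most $R$, and let $t\ge R$. The curve
\[s\mapsto\Phi_{t+B(x)-B(\gamma(s))}(\gamma(s))\]
joins $\Phi_tx$ to $\Orb(y)$. Its velocity is the image under the flow of the component of $\gamma'$ orthogonal to $V$. So its length is at most $Re^{R-t}$, which proves (F3).
\end{proof}

We next correct the volume, using Moser's method \cite{Moser}. As in \cite{BW,Why}, the isoperimetric inequality is what makes a bounded correction possible.

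\begin{lemma}\label{lem:volume}
Let $\mu$ be the volume measure of $g$. Let $\mathcal J$ be a smooth positive function on $X$ with $\mathcal J$, $1/\mathcal J$ and $|\nabla\mathcal J|$ at most $M$. There is a diffeomorphism $\theta$ of $X$ with $\theta^*(\mathcal J\mu)=\mu$ whose bi-Lipschitz constant and distance from the identity are bounded in terms of $n,b,M$.
\end{lemma}
\begin{proof}
Put $\phi=1-\mathcal J$. We first find a smooth vector field $W$ with $\Div W=\phi$ and with $W$ and $\nabla W$ bounded.

Since $\Div(-\nabla B)\ge1$, integration by parts gives $\int|\zeta|\le\int|\nabla\zeta|$ for $\zeta\in C_c^\infty(X)$. By the Hahn--Banach theorem there is a bounded measurable field $W_0$ with $\int\phi\zeta=-\int\langle W_0,\nabla\zeta\rangle$ for all such $\zeta$.

Let $\chi_j$ be the partition of unity for $\tilde g$ from Section \ref{sec:background}. Take $r$ so small that any two intersecting supports lie well inside a coordinate cube of a fixed size. Define
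\[\nu_j=\frac{\chi_j}{\int\chi_j},\qquad a_j=\int\phi\chi_j,\qquad a_{jk}=\int\langle W_0,\chi_j\nabla\chi_k-\chi_k\nabla\chi_j\rangle.\]
The $a_{jk}$ are bounded and antisymmetric, and vanish unless the supports of $\chi_j$ and $\chi_k$ meet. They satisfy $\sum_ka_{jk}=a_j$. Hence
\[\phi=\sum_j(\phi\chi_j-a_j\nu_j)+\sum_{j<k}a_{jk}(\nu_j-\nu_k).\]
Each term is smooth, has integral zero and bounded $C^1$ norm, and is supported well inside a coordinate cube. The density of $\mu$ in these coordinates is bounded above and below and has bounded gradient. The usual proof of the compactly supported Poincar\'e lemma, by iterated integration, writes each term as the divergence of a smooth field of bounded $C^1$ norm supported in the cube. The cubes have bounded overlap, so the sum $W$ of these fields is as required.

Put $\mathcal J_t=1-t\phi$, and let $\theta_t$, $0\le t\le1$, be the flow of the time-dependent field $W/\mathcal J_t$. Then
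\[\frac d{dt}\theta_t^*(\mathcal J_t\mu)=\theta_t^*\bigl((\Div W-\phi)\mu\bigr)=0.\]
The field and its covariant derivative are bounded, so $\theta=\theta_1$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hadamard}]
Suppose that no constants work for some $n,b,L,C$. Then for each $m$ there is a quasi-isometry $f_m:X_m\to Y_m$, as in the theorem, for which $D=L'=m$ fails.

Choose $\omega_m\in\partial X_m$. Apply Proposition \ref{prop:hadamard} at $\omega_m$ and at $\partial f_m(\omega_m)$. Theorem \ref{thm:main} gives diffeomorphisms $F_m$, forming a tame family for the metrics $\tilde g$, with $\sup_md(F_m,f_m)<\infty$.

Let $\mathcal J_m$ be the Jacobian of $F_m$ for the original metrics. Since $\nabla-\tilde\nabla$ is bounded, the functions $\mathcal J_m$ satisfy the hypothesis of Lemma \ref{lem:volume} with a common $M$. The resulting diffeomorphisms $F_m\circ\theta_m$ preserve volume, are uniformly bi-Lipschitz, and are at uniformly bounded distance from $f_m$. This is a contradiction for large $m$.
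\end{proof}

\subsection{Metric Similarity Spaces}\label{sec:mss}
We recall the parts of \cite[Definitions 3.3 and 3.6]{Luk} that we need. The base $H$ is a complete metric space homeomorphic to a Euclidean space. It has a group $\Gamma$ of isometries with a compact fundamental domain $K$, and a homothety $\alpha$ of ratio $a>1$. The space $H^+=H\times\R^+$ carries a Riemannian metric for which the maps
\[(p,t)\mapsto(\gamma p,t)\quad(\gamma\in\Gamma),\qquad(p,t)\mapsto(\alpha p,at)\]
are isometries. We understand $H^+$ to have a product smooth structure, as it does in the examples of \cite{Luk}. This is used only in dimension four.

By \cite[Lemma 3.17 and Theorem 3.19]{Luk}, $H^+$ is Gromov hyperbolic with boundary $H\cup\{\infty\}$, and the identity is a quasi-isometry from $H^+$ to the Bonk--Schramm metric
\begin{equation}\label{eq:con}
\bigl((p,t),(q,t')\bigr)\mapsto2\log\frac{d_H(p,q)+\max\{t,t'\}}{\sqrt{tt'}}.
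\end{equation}
The point $\infty$ is the \emph{vertical direction}.

\begin{prop}\label{prop:mss}
$H^+$ has bounded geometry, and $\Phi_s(p,t)=(p,e^st)$ is a regular vertical flow toward $\infty$.
\end{prop}
\begin{proof}
The group $G$ generated by the isometries above commutes with $\Phi$. The $G$-translates of the compact set $K\times[1,a]$ cover $H^+$. This gives bounded geometry, (F2), and regularity. The orbits are geodesics for \eqref{eq:con}, which gives (F1).

If $(p,t)$ and $(q,t')$ are within distance $R$, then $d_H(p,q)\le R't$, where $R'$ depends only on $R$ and $H^+$. Move $(p,e^st)$ into $K\times[1,a]$ by an element of $G$. The points $(p,e^st)$ and $(q,e^st)$ become points $(p_1,t_1)$ and $(q_1,t_1)$ with $d_H(p_1,q_1)\le aR'e^{-s}$. By compactness, their distance in $H^+$ tends to zero uniformly as $s\to\infty$. This is (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mss}]
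The second assertion follows from Proposition \ref{prop:mss} and Theorem \ref{thm:main}.

For the first, let $\varphi:H_1\to H_2$ be a quasi-symmetry. Consider the extension used in \cite{TV,Luk},
\[f(p,t)=\Bigl(\varphi(p),\ \sup_{d(p,q)\le t}d(\varphi p,\varphi q)\Bigr).\]
Since $H_1$ is connected and unbounded, there is $q$ with $d(p,q)=t$. By quasi-symmetry, the supremum is comparable to $d(\varphi p,\varphi q)$ for any such $q$.

By \eqref{eq:con}, two points $(p,t)$ and $(p',t')$ are at bounded distance exactly when $t/t'$, $t'/t$ and $d(p,p')/t$ are bounded. Quasi-symmetry shows that $f$ preserves this relation, and that the same construction for $\varphi^{-1}$ is an inverse of $f$ up to bounded error. Both spaces are geodesic, so $f$ is a quasi-isometry. It preserves the vertical direction and has boundary map $\varphi$. Now apply the second assertion.
\end{proof}

\subsection{Homogeneous and Symmetric Spaces}

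\begin{proof}[Proof of Corollary \ref{cor:heis}]
The space $\Hyp^2_\C$ is a metric similarity space whose base is the first Heisenberg group \cite[Proposition 4.11]{Luk}, so Theorem \ref{thm:mss} applies. A quasi-symmetry of $S^3=\partial\Hyp^2_\C$ is the boundary map of a quasi-isometry \cite{BS}, so Theorem \ref{thm:hadamard} applies to it.
\end{proof}

A homogeneous manifold of negative curvature is pinched, and it is simply connected \cite{Hei}. After rescaling, Theorem \ref{thm:hadamard} therefore applies to all such manifolds. This removes from \cite[Theorem 1.4]{Luk} the assumptions of rationality and of a grading, the restriction on dimension, and the condition on the vertical direction.

\begin{cor}
Every quasi-isometry between symmetric spaces of non-compact type is at bounded distance from a bi-Lipschitz diffeomorphism.
\end{cor}
\begin{proof}
By Kleiner--Leeb \cite[Theorems 1.1.2 and 1.1.3]{KL}, the map is at bounded distance from a product of quasi-isometries between irreducible factors, and those between factors of higher rank are at bounded distance from homotheties. Apply Theorem \ref{thm:hadamard}, after rescaling, to the factors of rank one.
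\end{proof}

\subsection{Comparison with Earlier Results}\label{sec:compare}
The closest results are Theorems \ref{thm:xie} and \ref{thm:luk}. Xie already constructs a uniform homeomorphism that sends the geodesics ending at one boundary point to geodesics, and his estimates for it depend only on the pinching and the quasi-isometry constants. Proposition \ref{prop:uniform} follows this plan. It differs in the parametrization of the geodesics, which is chosen to match two smooth height functions. This is what gives access to dimension four.

The induction on colors is due to Tukia and \vaisala{}. The use of three-dimensional approximation at successive scales goes back to Carleson's extension theorem from $\R^3$ to $\R^4$ \cite{Car}, and the treatment of $\Hyp^4_\R$ in \cite{TV} also relies on three-dimensional approximation. Combining Theorem \ref{thm:EK} with compactness to obtain finiteness is an idea of Cheeger and Kister \cite{CK}.

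Attie \cite{Att2} developed a surgery theory for classifying manifolds of bounded geometry, in dimension at least five, up to bi-Lipschitz diffeomorphism. He notes there that uniformly finite homology with finite coefficients is ordinary locally finite homology, and the same principle underlies Lemma \ref{lem:step}. His report \cite{Att1} announces quasi-conformal extension theorems in high dimensions, including the solution of a problem of Pansu. We have not seen its full text, and it may overlap with the high-dimensional part of Theorem \ref{thm:hadamard}. We know of no earlier result that covers the complex hyperbolic plane, or that gives smooth volume-preserving maps in all dimensions.

The detailed form of Theorem \ref{thm:luk}, namely \cite[Theorem 3.40]{Luk}, also places the bi-Lipschitz map within $\epsilon$ of a prescribed lift of the boundary map. The compactness in \cite[Lemma 3.31]{Luk} makes such a lift a uniform homeomorphism. So in dimensions other than four, Corollary \ref{cor:smoothing} gives this statement with a diffeomorphism. In dimension four we approximate the lift of Proposition \ref{prop:uniform}, and make no claim about arbitrary lifts.

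\subsection{Concluding Remarks}
Theorem \ref{thm:hadamard} has no equivariant version. Farrell and Jones \cite{FJ} constructed closed negatively curved manifolds that are homeomorphic but not diffeomorphic. A lift of such a homeomorphism is at bounded distance from a bi-Lipschitz diffeomorphism, but not from an equivariant one.

Our constants come from compactness arguments and are not explicit.

\begin{prob}
Find an explicit bound for $L'$ in Theorem \ref{thm:hadamard}, for instance for $X=Y=\Hyp^2_\C$.
\end{prob}

Xie \cite{Xie} asks whether Theorem \ref{thm:xie} holds for all Hadamard manifolds. Flat strips violate (F3) for the flow along geodesics, so our argument does not settle even the following case.

\begin{prob}
Is every quasi-isometry between Gromov hyperbolic Hadamard manifolds of bounded curvature at bounded distance from a bi-Lipschitz diffeomorphism?
\end{prob}

\begin{thebibliography}{99}
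\bibitem{Att1} O. Attie, \emph{Quasi-isometry classification of coarse Hadamard manifolds}, DIMACS Technical Report 98-47, 1998.
\bibitem{Att2} O. Attie, \emph{A surgery theory for manifolds of bounded geometry}, arXiv:math/0312017.
\bibitem{Bing} R. H. Bing, \emph{An alternative proof that 3-manifolds can be triangulated}, Ann. of Math. 69 (1959), 37--65.
\bibitem{BW} J. Block and S. Weinberger, \emph{Aperiodic tilings, positive scalar curvature, and amenability of spaces}, J. Amer. Math. Soc. 5 (1992), 907--918.
\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Car} L. Carleson, \emph{The extension problem for quasiconformal mappings}, in Contributions to Analysis, Academic Press, 1974, 39--47.
\bibitem{Cerf} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.
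\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992), 327--372.
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.
\bibitem{CK} J. Cheeger and J. Kister, \emph{Counting topological manifolds}, Topology 9 (1970), 149--151.
\bibitem{DS} S. Donaldson and D. Sullivan, \emph{Quasiconformal 4-manifolds}, Acta Math. 163 (1989), 181--252.
\bibitem{EK} R. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.
\bibitem{Eich} J. Eichhorn, \emph{The boundedness of connection coefficients and their derivatives}, Math. Nachr. 152 (1991), 145--158.
\bibitem{FJ} F. T. Farrell and L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989), 899--908.
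\bibitem{Hei} E. Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. 211 (1974), 23--34.
\bibitem{HI} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977), 481--491.
\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504--537.
\bibitem{KS} R. Kirby and L. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Studies 88, Princeton, 1977.
\bibitem{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997), 115--197.
\bibitem{Luk} A. Lukyanenko, \emph{Bi-Lipschitz extension from boundaries of certain hyperbolic spaces}, arXiv:1112.2684.
\bibitem{Moise} E. Moise, \emph{Affine structures in 3-manifolds V}, Ann. of Math. 56 (1952), 96--114.
\bibitem{Moser} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.
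\bibitem{Mun} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960), 521--554.
\bibitem{Sul} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric Topology, Academic Press, 1979, 543--555.
\bibitem{TV} P. Tukia and J. \vaisala{}, \emph{Quasiconformal extension from dimension $n$ to $n+1$}, Ann. of Math. 115 (1982), 331--348.
\bibitem{Why} K. Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. 99 (1999), 93--112.
\bibitem{Xie} X. Xie, \emph{Quasi-isometries between negatively curved Hadamard manifolds}, J. London Math. Soc. 79 (2009), 15--32; arXiv:0711.1681.
\end{thebibliography}

\end{document}
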